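\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CF}{\mathcal F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\sign}{\operatorname{sign}}

\begin{document}

\title[Secondary classes for compact foliations]
{Secondary Classes and Pontryagin Numbers for Compact Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 57R32; Secondary 57R30, 57R20, 57R85, 37C27}
\keywords{compact foliation, secondary characteristic class,
periodic flow, Pontryagin number, circle action}

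\begin{abstract}
Let $\CF$ be a smooth foliation of a closed manifold, all of whose
leaves are compact. The residual secondary classes of $\CF$ are known
to vanish. We show that the other secondary classes need not. For
every $k\geq1$ we construct a framed compact foliation of codimension
$4k-1$ on which $2^{k-1}$ secondary classes are linearly independent.
The first example has codimension three, which is the least possible.
The construction rests on a surgery that replaces the isolated fixed
points of a circle action by closed orbits of unbounded length. It
also shows that every oriented cobordism class of dimension $4k$ has a
nonzero multiple represented by a manifold foliated by circles. In
particular, a closed four-manifold foliated by circles can have
nonzero signature. We make no claim about rigid classes or about the
nonresidual classes of unframed foliations.
\end{abstract}

\maketitle
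\tableofcontents

\section{Introduction}

A foliation is \emph{compact} if all its leaves are compact. If the
ambient manifold is closed and the volumes of the leaves are bounded,
then the holonomy groups are finite and the foliation is Riemannian
\cite{Eps76}. In that case the secondary classes vanish, and so does
the real Pontryagin ring of the normal bundle in degrees above the
codimension \cite{Pas71}. Sullivan showed that the volumes need not be
bounded \cite{Sul76}. The problem considered here is whether
compactness of the leaves alone forces the same vanishing.

\subsection{Prior work}

On a closed manifold, the volumes of the leaves of a compact foliation
are bounded in codimension one by Reeb stability. They are bounded in
codimension two by work of Epstein, Edwards--Millett--Sullivan, and
Vogt \cite{Eps72,EMS77,Vog76}. Sullivan's counterexample has
codimension four. Epstein and Vogt found one in codimension three
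\cite{EV78}.

The vanishing theorems that allow unbounded volume are
measure-theoretic. Building on Duminy's work in codimension one,
Heitsch and Hurder introduced Weil measures and applied them to
compact foliations \cite{HH84}. The theorems of Hurder \cite{Hur86}
and Hurder--Katok \cite{HK87} imply more generally that the residual
classes in $H^*(WO_q)$ vanish when the leaves have subexponential
growth. See \cite{Hur09} for a survey. These arguments restrict a
class to measurable saturated sets, which is possible when its
curvature factor has the maximal weight $q$. They leave the
nonresidual classes undecided. We know of no earlier compact foliation
of a closed manifold with a nonzero secondary class.

Three ideas used below come from earlier work. Closing orbits by
cancelling torus rotations along the sides of a polygon is the
mechanism of Epstein and Vogt \cite{EV78}. Connected sums at fixed
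points were used by Januszkiewicz to produce local torus actions of
positive rank on manifolds with nonzero signature; see \cite{CG86}.
Obtaining secondary classes from Pontryagin classes by passing to the
frame bundle is a standard device; see \cite{KT75,Hur24}. What is
added here is a version of the Epstein--Vogt construction with
prescribed boundary actions, a block that absorbs four fixed points of
the same sign, and a supply of circle actions with isolated fixed
points on manifolds with only one nonzero rational Pontryagin class.

\subsection{Main results and proof strategy}

A \emph{periodic flow} is a nowhere vanishing smooth vector field all
of whose orbits are closed. The periods are not assumed to be bounded.
The algebra $W_q$ and its generators $h_i,c_i$ are recalled in
Section~\ref{sec:conventions}.

\begin{thm}\label{thm:main}
Let $k\geq1$.
\begin{enumerate}
\item Every class in the oriented cobordism group $\Omega^{\SO}_{4k}$
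has a nonzero multiple represented by a closed manifold with a
periodic flow.
\item There is a closed connected oriented $4k$-manifold $M$ with a
periodic flow such that $p_j(M)=0$ in rational cohomology for $0<j<k$,
and $p_k[M]\neq0$.
\item There is a closed manifold $P$ with a smooth framed compact
foliation of codimension $q=4k-1$ for which the $2^{k-1}$ classes
\[
 \Bigl[\,h_{2k}\prod_{j\in S}h_{2j}\cdot c_{2k}\Bigr]\in H^*(W_q),
 \qquad S\subset\{k+1,\ldots,2k-1\},
\]
have linearly independent images in $H^*(P;\R)$.
\end{enumerate}
\end{thm}

For $k=1$, part (3) gives a compact foliation of codimension three on
a closed seven-manifold with $[h_2c_2]\neq0$. No example exists in
lower codimension, by Remark~\ref{rem:riemannian}.

The argument is arranged as follows. Section~\ref{sec:polygon}
constructs periodic flows on manifolds lying over a polygon.
Section~\ref{sec:surgery} uses a square and an octagon to remove
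isolated fixed points from circle actions, which proves (1).
Section~\ref{sec:bordism} combines localization with a bordism
argument to eliminate the lower Pontryagin classes, which proves (2).
Section~\ref{sec:secondary} evaluates the secondary classes on the
normal frame bundle.

\section{Conventions and foundations}\label{sec:conventions}

Manifolds, actions, and foliations are of class $C^\infty$. We write
$S^1=\R/\Z$. Cohomology is rational unless other coefficients are
shown.

\subsection{Secondary classes}

Let
\[
 W_q=\Lambda(h_1,\ldots,h_q)\otimes
 \R[c_1,\ldots,c_q]/(\deg>2q),
\]
where $\deg c_i=2i$, $\deg h_i=2i-1$, and $dh_i=c_i$. A foliation of
codimension $q$ on $P$ is \emph{framed} if its normal bundle is
trivialized. A Bott connection with curvature $R$ then defines a dga
map $W_q\to\Omega^\bullet(P)$. It sends $c_i$ to the coefficient of
$t^i$ in $\det(1+tR/2\pi)$, and $h_i$ to the Chern--Simons primitive
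of that form determined by the framing. The induced map on cohomology
is independent of the Bott connection \cite{BH72}. Its values in
positive degrees are the \emph{secondary classes}. On any vector
bundle with connection, the form $c_{2j}$ represents $p_j$.

For $J=(j_1\leq\cdots\leq j_s)$ put $c_J=c_{j_1}\cdots c_{j_s}$ and
$|J|=j_1+\cdots+j_s$. Vey's basis of $H^{>0}(W_q)$ consists of the
classes $h_{i_1}\cdots h_{i_r}c_J$ with
\[
 i_1<\cdots<i_r,\qquad i_1\leq j_1,\qquad |J|\leq q<i_1+|J|;
\]
see \cite{God74}. Such a class is \emph{residual} if $|J|=q$, and
\emph{rigid} if $i_1+|J|>q+1$.

\begin{rem}\label{rem:riemannian}
Every Vey class has $2|J|>q$. For a Riemannian foliation, the
transverse Levi-Civita connection is a Bott connection with basic
curvature, so $c_J$ vanishes as a form when $2|J|>q$. All secondary
classes then vanish. This applies to every framed compact foliation of
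codimension at most two on a closed manifold.
\end{rem}

\subsection{Circle actions with isolated fixed points}

For a vector $w=(w_1,\ldots,w_n)$ of nonzero integers, let $X_w$ be
the generator of the action $t\cdot z=(e^{2\pi i w_jt}z_j)_j$ on
$\C^n$ and on $S^{2n-1}$.

Let $S^1$ act on a closed oriented $4k$-manifold $W$ with isolated
fixed points. Near a fixed point $x$ there is a chart in $\C^{2k}$ in
which the generator is $X_{w(x)}$ with all weights positive. We call
it a \emph{positive chart}. Put $\epsilon(x)=1$ if this chart
preserves orientation, and $\epsilon(x)=-1$ otherwise. The equivariant
signature theorem gives
\begin{equation}\label{eq:signature}
 \sign(W)=\sum_x\epsilon(x);
\end{equation}
see \cite{AH70}.

Write $H^*_{S^1}(\mathrm{pt})=\Q[u]$. The localization theorem
\cite{AB84} says that, for any circle action on a closed oriented
manifold, the integral of an equivariant class $\alpha$ is
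\[
 \sum_F\int_F\frac{\alpha|_F}{e_{S^1}(\nu_F)},
\]
where $F$ runs over the components of the fixed set. For $W$ as above
and a partition $I=(i_1,\ldots,i_r)$, possibly empty, put
\begin{equation}\label{eq:kappa}
 \kappa_I(W)=\sum_x\epsilon(x)\,
 \frac{\prod_{l=1}^r e_{i_l}\bigl(w_1(x)^2,\ldots,w_{2k}(x)^2\bigr)}
      {w_1(x)\cdots w_{2k}(x)},
\end{equation}
where $e_i$ is the $i$th elementary symmetric polynomial. Localization
of the equivariant Pontryagin classes gives
\begin{equation}\label{eq:localization}
 \int_Wp_I^{S^1}=\kappa_I(W)\,u^{2(|I|-k)}.
\end{equation}
In particular, $\kappa_I(W)$ is the Pontryagin number $p_I[W]$ when
$|I|=k$.

\subsection{Gluing periodic flows}

\begin{defn}
Let $V$ be a periodic flow on a compact manifold, tangent to the
boundary. It is \emph{standard} along a boundary component $B$ if it
agrees to infinite order along $B$ with the generator of a circle
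action defined near $B$.
\end{defn}

\begin{lem}\label{lem:gluing}
Suppose that periodic flows are standard along two boundary
components, and that these components are identified by an equivariant
diffeomorphism. Then the flows combine to a periodic flow on the glued
manifold.
\end{lem}

\begin{proof}
Use equivariant collars to define the smooth structure. The two
actions combine to the product action on $B\times(-1,1)$. On each side
of $B\times\{0\}$, the given field differs from the generator of this
action by a field that is flat along $B\times\{0\}$. The combined
field is therefore smooth. Each of its orbits is an orbit in one of
the pieces.
\end{proof}

\section{Periodic flows over polygons}\label{sec:polygon}

\subsection{Labelled polygons}

Let $D\subset\R^2$ be a compact convex polygon. Let $f,g$ be smooth
functions on $\R^2$ that are positive on the interior $D^\circ$ and
have no common zero in $D$. Assume that the zero set of $f$ in $D$ is
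a nonempty union of edges, the \emph{$f$-edges}, along which
$df\neq0$. Make the same assumption on $g$. Call the remaining edges
\emph{free}, and assume that free and nonfree edges alternate around
$\partial D$.

For integers $n_1,n_2\geq1$, put
\begin{equation}\label{eq:Z}
 Z=\bigl\{(x,z,z')\in D\times\C^{n_1}\times\C^{n_2}:
 |z|^2=f(x),\ |z'|^2=g(x)\bigr\}.
\end{equation}
The two equations have independent differentials. At an endpoint of a
free edge, the affine function defining that edge has differential
independent of the differential of whichever of $f,g$ vanishes there.
Hence $Z$ is a compact smooth manifold, and $\partial Z$ is the part
lying over the free edges.

Fix linear circle actions with nonzero weights on $\C^{n_1}$ and on
$\C^{n_2}$. Their generators $Y_1,Y_2$ define an action of $\R^2/\Z^2$
on $Z$. The field $Y_1$ vanishes exactly over the $f$-edges, and $Y_2$
vanishes exactly over the $g$-edges.

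\begin{defn}\label{def:labels}
A \emph{compatible labelling} assigns a pair $(m_1^E,m_2^E)$ of
nonzero integers to each free edge $E$, subject to two conditions. On
the two free edges adjacent to an $f$-edge, $m_2$ has the same sign.
On the two free edges adjacent to a $g$-edge, $m_1$ has the same sign.
\end{defn}

\subsection{Closing the orbits}

\begin{prop}[Polygon lemma]\label{prop:polygon}
For every compatible labelling there is a periodic flow on $Z$ that
agrees to infinite order with $m_1^EY_1+m_2^EY_2$ along the boundary
over each free edge $E$.
\end{prop}

\begin{proof}
We first choose a smooth map $v=(v_1,v_2):D\to\R^2$ such that:
\begin{enumerate}
\item[(a)] $v=(m_1^E,m_2^E)$ near each free edge $E$;
\item[(b)] $v_2\neq0$ on the $f$-edges, and $v_1\neq0$ on the
$g$-edges;
\item[(c)] for some signs $\delta,\delta'$, the map $v$ takes the four
values $(\pm3,\delta)$ and $(\delta',\pm3)$ on $\partial D$.
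\end{enumerate}
Compatibility prescribes one sign for $v_2$ on each $f$-edge, and
$v_1$ is unrestricted in the interior of that edge. The situation on
the $g$-edges is symmetric. We may therefore prescribe the first two
values in (c) at interior points of an $f$-edge, and the last two at
interior points of a $g$-edge. With the signs fixed, all the
conditions are convex, so a partition of unity produces $v$.

Identify $D^\circ$ with $\R^2$ by a diffeomorphism, and use polar
coordinates $(r,\theta)$ with $\theta\in\R/\Z$. Let $C_r$ be the
circle of radius $r$. Along the straight segment in $D$ from the point
$r=0$ to a point $b\in\partial D$, the function $r$ tends to infinity.
Thus $C_r$ meets this segment, and the points of intersection tend to
$b$ as $r\to\infty$. Consequently there is $r_0>0$ such that, for
$r\geq r_0$, the circle $C_r$ contains four arcs on which $v$ is
within $1/2$ of the four respective values in (c).

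For $\lambda\in\R^2$, the largest inner product of $\lambda$ with one
of these four values is at least
\[
 \max\bigl(3|\lambda_1|-|\lambda_2|,\ 3|\lambda_2|-|\lambda_1|\bigr)
 \geq|\lambda|.
\]
Hence $\langle\lambda,v\rangle\geq|\lambda|/2$ on one of the four
arcs. For each $r\geq r_0$, the function
\[
 \lambda\longmapsto\int_0^1e^{\langle\lambda,v(r,\theta)\rangle}\,d\theta
\]
is therefore proper and has positive definite Hessian. Its unique
critical point $\lambda(r)$ is smooth for $r>r_0$, by the implicit
function theorem.

Choose smooth functions $\chi(r)$ and $\beta(r)$ such that $\chi=0$
for $r\leq r_0+1$ and $\chi=1$ for $r\geq r_0+2$, while $\beta=0$ for
$r\leq r_0+2$ and $\beta=1$ for $r\geq r_0+3$. Let $\rho(r,\theta)$ be
the function $e^{\chi(r)\langle\lambda(r),v(r,\theta)\rangle}$ divided
by its integral in $\theta$. Then $\rho$ is smooth and positive on
$D^\circ$, and it equals $1$ near $r=0$. The critical point equation
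gives
\begin{equation}\label{eq:balance}
 \int_0^1\rho\,d\theta=1,
 \qquad
 \beta(r)\int_0^1v\rho\,d\theta=0
 \qquad(r>0).
\end{equation}

Normalizing $z$ and $z'$ identifies the part $Z^\circ$ of $Z$ over
$D^\circ$ with $D^\circ\times S^{2n_1-1}\times S^{2n_2-1}$. On this
product, consider the smooth vector field
\[
 V_0=\rho^{-1}\partial_\theta+Y_1.
\]
Take a locally finite partition of unity $(\psi_j)_{j\geq0}$ on
$[0,\infty)$ whose members have compact support and are constant near
$0$. Each $\psi_j(r)V_0$ has compact support in $Z^\circ$, and so is a
smooth field on $Z$. Choose $\eta_j>0$ such that
$\|\eta_j\psi_j(r)V_0\|_{C^j(Z)}\leq2^{-j}$, and put
$\varphi=\sum_j\eta_j\psi_j>0$. The series for $\varphi(r)V_0$
converges in $C^\infty(Z)$, and its sum is flat along
$Z\setminus Z^\circ$. Extend $\beta$ by $1$ over $\partial D$, and
define
\begin{equation}\label{eq:flow}
 V=\varphi(r)V_0+\beta\,(v_1Y_1+v_2Y_2).
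\end{equation}
This field is smooth on $Z$. By (a), it has the required jets along
$\partial Z$.

It remains to examine the orbits. Over a free edge, $V$ generates a
circle action without fixed points. Over a point $x$ of an $f$-edge,
it equals $v_2(x)Y_2$, which is nonzero by (b) and has closed orbits.
The $g$-edges are treated in the same way. Over the point $r=0$, the
field is $\varphi(0)Y_1$.

Over $C_r$ with $r>0$, the flow preserves $r$ and satisfies
$\dot\theta=\varphi(r)/\rho>0$. By \eqref{eq:balance}, the base point
returns after time $1/\varphi(r)$. During that time the fibre
coordinates are moved by the element
\[
 \int_0^1\bigl(\varphi(r)\,(1,0)+\beta(r)v\bigr)
 \frac{\rho}{\varphi(r)}\,d\theta=(1,0)
\]
of $\R^2$. This element lies in $\Z^2$ and acts trivially, so the
orbit is closed.
\end{proof}

\section{Removal of isolated fixed points}\label{sec:surgery}

Throughout this section $n=2k$. A \emph{hole} in an oriented
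$2n$-manifold is obtained by deleting an invariant open ball around an
isolated fixed point of a locally defined circle action. Its weights
and its sign are those of the fixed point. Radial projection in a
positive chart identifies the boundary of the hole equivariantly with
$(S^{2n-1},X_w)$.

\subsection{Changing the weights}

\begin{lem}\label{lem:cylinder}
Let $w,w'\in\Z^n$ have positive entries. There is a periodic flow on
$[0,1]\times S^{2n-1}$ that agrees to infinite order with $X_w$ at one
end and with $X_{w'}$ at the other.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:gluing}, it suffices to change one weight, say the
first. In \eqref{eq:Z}, take
\[
 D=[0,1]^2,\qquad f=x_2,\qquad g=1-x_2,\qquad(n_1,n_2)=(1,n-1).
\]
Then $Z=[0,1]\times S^{2n-1}$. Let $Y_1$ have weight $1$, and let
$Y_2$ have weights $w_2,\ldots,w_n$. The labels $(w_1,1)$ and
$(w_1',1)$ on the two free edges are compatible, so
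Proposition~\ref{prop:polygon} applies.
\end{proof}

Such a cylinder joins two holes compatibly with orientations exactly
when their signs are opposite. By \eqref{eq:signature}, cylinders
alone therefore suffice only when the signature is zero.

\subsection{Four holes of the same sign}

\begin{lem}\label{lem:block}
The complement of four disjoint open balls in $S^2\times S^{2n-2}$
carries a periodic flow that is standard along the boundary, and whose
boundary components are four holes of the same sign.
\end{lem}

\begin{proof}
Take $(n_1,n_2)=(1,n-1)$, $f=1-x_1^2$, and $g=1-x_2^2$, and let all
weights of $Y_1$ and $Y_2$ be $1$. Over the square $[-1,1]^2$, the
equations in \eqref{eq:Z} define $S^2\times S^{2n-2}$. Let $D$ be the
octagon
\[
 D=\{x\in[-1,1]^2:|x_1|+|x_2|\leq3/2\}.
\]
Near the point over a corner $(\delta_1,\delta_2)\in\{\pm1\}^2$, the
functions $(z,z')$ form a chart. The part deleted there is the convex
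open ball
\[
 \sqrt{1-|z|^2}+\sqrt{1-|z'|^2}>3/2.
\]
Thus $Z$ is the complement of four balls.

Label the free edge that cuts off $(\delta_1,\delta_2)$ by
\[
 (m_1,m_2)=(\delta_2,\delta_1).
\]
Both free edges adjacent to the $f$-edge $x_1=\delta_1$ have
$m_2=\delta_1$. Both free edges adjacent to the $g$-edge
$x_2=\delta_2$ have $m_1=\delta_2$. The labelling is therefore
compatible, and Proposition~\ref{prop:polygon} gives the flow.

Orient $S^2\times S^{2n-2}$ by the chart at $(1,1)$. The chart
$(z,z')$ at $(\delta_1,\delta_2)$ then has orientation sign
$\delta_1\delta_2$. To make it a positive chart for
$\delta_2Y_1+\delta_1Y_2$, we conjugate $z$ if $\delta_2=-1$, and we
conjugate all $n-1$ coordinates of $z'$ if $\delta_1=-1$. This
multiplies the orientation by $\delta_2\delta_1^{n-1}$. The sign of
the hole is consequently $\delta_1^n\delta_2^2$, which is $1$ because
$n$ is even.
\end{proof}

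\subsection{The surgery theorem}

\begin{thm}\label{thm:surgery}
Let $W$ be a closed oriented $4k$-manifold, not necessarily connected,
with a circle action whose fixed points are isolated. Suppose that
$\sign(W)=4a$ with $a\in\Z$. Then oriented $0$-surgeries on the
disjoint union of $W$ and $|a|$ copies of $S^2\times S^{4k-2}$ produce
a closed manifold $M$ with a periodic flow. The manifold $M$ is
oriented cobordant to $W$. If $0<j<k$ and $p_j(W)=0$, then $p_j(M)=0$.
\end{thm}

\begin{proof}
Delete small invariant balls around the fixed points of $W$. On the
complement, the generator of the action is a periodic flow, standard
along the boundary. By \eqref{eq:signature}, the signs of the holes
add up to $4a$. Add $|a|$ copies of the block in
Lemma~\ref{lem:block}, oriented so that the sum of all the signs
becomes zero. Call this disjoint union $M_0$.

Pair the holes of opposite signs, and join each pair by a cylinder
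from Lemma~\ref{lem:cylinder}. The result is a closed oriented
manifold $M$, which has a periodic flow by Lemma~\ref{lem:gluing}.
Each cylinder performs an oriented $0$-surgery. Since
$S^2\times S^{4k-2}$ bounds, $M$ is cobordant to $W$.

For $0<j<k$, the group $H^{4j}(M,M_0)$ is a sum of copies of
$H^{4j-1}(S^{4k-1})=0$. Hence $H^{4j}(M)\to H^{4j}(M_0)$ is injective.
Products of spheres are stably parallelizable, so $p_j(W)=0$ implies
$p_j(M_0)=0$, and therefore $p_j(M)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Products of the spaces $\CP^{2j}$ span $\Omega^{\SO}_{4k}\otimes\Q$
\cite[Section 18]{MS74}, and each has a circle action with isolated
fixed points. A nonzero multiple of a given class is thus represented
by a disjoint union of such products, suitably oriented. Apply
Theorem~\ref{thm:surgery} to four copies of this union.
\end{proof}

\section{Circle actions with one Pontryagin class}\label{sec:bordism}

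The computation in Section~\ref{sec:secondary} needs the lower
Pontryagin classes themselves to vanish. Vanishing of the decomposable
Pontryagin numbers does not suffice. We first arrange vanishing near
the nonfree orbits, and then replace the rest of the manifold.

\subsection{Cobordism generators with small nonfree set}

\begin{defn}
A circle action on a closed manifold is \emph{good} if its fixed
points are isolated and all rational Pontryagin classes of positive
degree vanish on some neighborhood of the set of points with
nontrivial stabilizer.
\end{defn}

Disjoint unions of good actions are good. So are diagonal actions on
products. Indeed, the nonfree set of a product lies in the product of
the nonfree sets, and the total rational Pontryagin class is
multiplicative.

For $j\geq1$, put $d=2j-2$ and
\[
 G_j=\mathbb P(L\oplus\C\oplus\C)\longrightarrow(\CP^1)^d,
 \qquad L=\mathcal O(1,\ldots,1).
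\]
This manifold has real dimension $4j$, and $G_1=\CP^2$. For a
partition $\lambda$, put $G_\lambda=\prod_iG_{\lambda_i}$.

\begin{lem}\label{lem:generators}
The manifolds $G_\lambda$ with $|\lambda|=k$ form a basis of
$\Omega^{\SO}_{4k}\otimes\Q$.
\end{lem}

\begin{proof}
It suffices to show that the sum of the $2j$th powers of the Chern
roots of $G_j$ has nonzero integral \cite[Sections 16--18]{MS74}. The
roots coming from the base have square zero. The remaining stable
roots are $y+c,y,y$, where $c=c_1(L)$ and $y$ is the fibrewise
hyperplane class. Fibre integration sends a polynomial in $y$ to the
sum of the residues of its quotient by $y^2(y+c)$. It therefore sends
$(y+c)^{2j}$ to $(2j-1)c^d$, and $y^{2j}$ to $c^d$. The required
integral is $(2j+1)\,d!\neq0$.
\end{proof}

A torus of rank $d+2$ acts on $G_j$. We describe the circle action
belonging to $\xi=(m_1,\ldots,m_d,a,b)\in\Z^{d+2}$. It rotates the
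$i$th factor of the base with speed $m_i$, and this rotation is lifted
to $\mathcal O(1)$ with weights $0$ and $m_i$ at the two poles. It
also acts by scalars, with weights $a,b,0$, on the three summands. The
torus fixed points of the base are indexed by subsets
$A\subset\{1,\ldots,d\}$. Over the point $A$, the summands have
weights
\begin{equation}\label{eq:fibre-weights}
 (a+m_A,\ b,\ 0),\qquad m_A=\sum_{i\in A}m_i.
\end{equation}
Call $\xi$ \emph{admissible} if $m_1,\ldots,m_d,b$ are distinct primes
and all the integers $a+m_A$ and $a+m_A-b$ are prime to
$bm_1\cdots m_d$.

\begin{lem}\label{lem:admissible}
Admissible parameters define good actions on $G_j$, and they are
Zariski dense in $\Q^{d+2}$.
\end{lem}

\begin{proof}
The weights in \eqref{eq:fibre-weights} are distinct, so the fixed
points are isolated. Every nonfree point is fixed by $\Z/p$ for some
prime $p$.

Suppose that $p$ is none of the $m_i$. Then the fixed set of $\Z/p$
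lies in the fibres over the points $A$. The three weights in
\eqref{eq:fibre-weights} are not all congruent modulo $p$. In each
such fibre, the fixed set therefore lies in the union of the three
coordinate lines.

Suppose that $p=m_i$. Then the fixed set lies over finitely many
copies of the $i$th factor $\CP^1$. The three weights are pairwise
distinct modulo $p$, so over each copy the fixed set consists of three
sections.

The nonfree set is thus contained in a finite union of embedded
$2$-spheres. This union has no cohomology above degree two, so the
Pontryagin classes vanish on a neighborhood of it.

For density, let $m_1,\ldots,m_d,b$ be any distinct primes larger than
$2^{d+1}$. At most $2^{d+1}$ residues of $a$ are forbidden modulo each
prime. By the Chinese remainder theorem, infinitely many values of $a$
are admissible. A polynomial vanishing at all admissible parameters
therefore vanishes identically in $a$ for every such tuple of primes.
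These tuples are Zariski dense, so the polynomial is zero.
\end{proof}

\subsection{Cancellation of the equivariant numbers}

\begin{lem}\label{lem:cancellation}
There is a closed oriented $4k$-manifold $W'$ with a good circle
action such that $\kappa_{(k)}(W')\neq0$, while $\kappa_I(W')=0$ for
every other partition $I$ with $|I|\leq2k$.
\end{lem}

\begin{proof}
Collect the numbers $\kappa_I$ with $|I|\leq2k$ into a vector
$\kappa$. Let $\mathcal K$ be the rational span of these vectors over
all good actions on closed oriented $4k$-manifolds.

Fix a partition $\lambda$ of $k$. Let $T$ be the product of the tori
acting on the factors of $G_\lambda$. The $T$-equivariant integral of
$p_I$ is a homogeneous rational polynomial $K_I(\xi)$ of degree
$2(|I|-k)$. It is zero if $|I|<k$. If $\xi$ is admissible in each
factor, then the corresponding circle action is good, and
\eqref{eq:localization} gives $\kappa_I=K_I(\xi)$.

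A linear functional that annihilates $\mathcal K$ therefore
annihilates the vector $(K_I(\xi))_I$ for a Zariski dense set of
$\xi$, and hence for $\xi=0$. Thus $\mathcal K$ contains $(K_I(0))_I$.
The entries of this vector are $p_I[G_\lambda]$ for $|I|=k$, and zero
otherwise.

The Pontryagin numbers form a basis of the dual of
$\Omega^{\SO}_{4k}\otimes\Q$. By Lemma~\ref{lem:generators}, the space
$\mathcal K$ consequently contains the coordinate vector indexed by
$(k)$. Write this vector as a rational combination of vectors of good
actions, and clear denominators. The resulting integer combination is
realized by disjoint unions and reversals of orientation.
\end{proof}

\subsection{Replacement of the free part}

We use the Pontryagin--Thom theorem in the following form
\cite{Las63,Sto68}. Let $\mathcal B\to B\SO$ be a fibration, and let
$\Omega^{\mathcal B}_m$ be the bordism group of closed $m$-manifolds
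with a lift of the stable tangent bundle to $\mathcal B$. Then the
fundamental class defines an isomorphism
\begin{equation}\label{eq:thom}
 \Omega^{\mathcal B}_m\otimes\Q\cong H_m(\mathcal B;\Q).
\end{equation}

\begin{thm}\label{thm:one-class}
For every $k\geq1$ there is a closed oriented $4k$-manifold $W$ with a
circle action having isolated fixed points, such that $p_j(W)=0$ for
$0<j<k$ and $p_k[W]\neq0$.
\end{thm}

\begin{proof}
Let $W'$ be as in Lemma~\ref{lem:cancellation}. Choose an invariant
smooth nonnegative function whose zero set is the nonfree set, and let
$U$ be its sublevel set at a small regular value. Then $U$ is a
compact invariant manifold with boundary, and its rational Pontryagin
classes vanish. The action on $\partial U$ is free. Put
$N=\partial U/S^1$. This is a closed oriented $(4k-2)$-manifold.

For $0<j<k$, the Gysin sequence
\[
 H^{4j-2}_{S^1}(U)\xrightarrow{\ u\ }H^{4j}_{S^1}(U)
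 \longrightarrow H^{4j}(U)
\]
gives a class $y_j\in H^{4j-2}_{S^1}(U)$ with
\begin{equation}\label{eq:divide}
 p_j^{S^1}(U)=u\,y_j.
\end{equation}
At a fixed point $x$, it restricts to
$e_j(w_1(x)^2,\ldots,w_{2k}(x)^2)\,u^{2j-1}$.

Let $\mathcal B$ be the homotopy fibre of the map
\[
 B\SO\times BS^1\times\prod_{0<j<k}K(\Q,4j-2)
 \longrightarrow\prod_{0<j<k}K(\Q,4j)
\]
with components $p_j-uy_j$, where $y_j$ now also denotes the
fundamental class of $K(\Q,4j-2)$. The classes $p_j-uy_j$ can replace
the classes $p_j$, $0<j<k$, in a set of polynomial generators for the
cohomology of the source. It follows that
\begin{equation}\label{eq:HB}
 H^*(\mathcal B)=\Q[u,y_1,\ldots,y_{k-1},p_k,p_{k+1},\ldots].
\end{equation}

The Borel construction $U\times_{S^1}ES^1$ carries the equivariant
tangent bundle, its canonical circle bundle, and the classes $y_j$. By
\eqref{eq:divide}, the map classifying these data lifts to
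$\mathcal B$. Fix a lift. The Borel construction of $\partial U$ is
homotopy equivalent to $N$, and the equivariant tangent bundle
restricts there to $TN\oplus\R^2$. Thus $N$ inherits a
$\mathcal B$-structure whose circle bundle is $\partial U\to N$.

We claim that the fundamental class of $N$ vanishes in
$H_{4k-2}(\mathcal B;\Q)$. By \eqref{eq:HB}, it suffices to evaluate
monomials $\alpha=u^ay_{i_1}\cdots y_{i_r}$ of degree $4k-2$. The
partition $I=(i_1,\ldots,i_r)$ has all parts less than $k$, and
\[
 |I|\leq\sum_l(2i_l-1)\leq2k-1.
\]
Hence $\kappa_I(W')=0$.

Close up $U$ by attaching the disc bundle associated with
$\partial U\to N$. The action extends, and the zero section $N$ is the
only new fixed set. By the Mayer--Vietoris sequence, $\alpha$ extends
to an equivariant class whose restriction to the zero section is the
ordinary class $\alpha|_N\in H^{4k-2}(N)$. The integral of this
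extension is zero, because its degree is less than $4k$. In the
localization formula, the isolated fixed points contribute
$\kappa_I(W')/u$, and the zero section contributes
$\pm\langle\alpha,[N]\rangle/u$. Therefore
$\langle\alpha,[N]\rangle=0$, which proves the claim.

By \eqref{eq:thom}, there is $m>0$ such that $m$ disjoint copies of
$N$ bound a compact $\mathcal B$-manifold $Q$. The map
$Q\to\mathcal B\to BS^1$ defines a principal circle bundle $E\to Q$
whose boundary consists of $m$ copies of $\partial U$. Glue
equivariantly to obtain the closed oriented $S^1$-manifold
\[
 W=\Bigl(\coprod_{i=1}^mU\Bigr)\cup E.
\]
The action on $E$ is free. The fixed point data of $W$ are therefore
$m$ copies of those of $W'$, and
\[
 p_k[W]=m\,\kappa_{(k)}(W')\neq0.
\]

The Borel construction of $E$ is homotopy equivalent to $Q$. Under
this equivalence, its equivariant tangent bundle is $TQ\oplus\R$ and
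its canonical circle bundle is $E$. The $\mathcal B$-structure of $Q$
extends the one induced from the copies of $U$. The lifts consequently
glue to a lift over $W\times_{S^1}ES^1$. Thus $p_j^{S^1}(W)$ is
divisible by $u$ for $0<j<k$. Since $u$ restricts to zero in $H^2(W)$,
we obtain $p_j(W)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Apply Theorem~\ref{thm:surgery} to four copies of the manifold in
Theorem~\ref{thm:one-class}. Let $M$ be a component of the result on
which $p_k$ has nonzero integral.
\end{proof}

\section{Secondary classes of the frame bundle}\label{sec:secondary}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
Let $M$ be as in part (2), and let $\nu$ be the normal bundle of its
foliation by orbits. It is oriented of rank $q=4k-1$, and
$TM\cong\nu\oplus\R$. Choose a metric on $\nu$, and let $\pi:P\to M$
be the bundle of oriented orthonormal frames. The preimages of the
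orbits are the leaves of a foliation $\CF$ of codimension $q$ on the
closed manifold $P$. Every leaf is diffeomorphic to $S^1\times\SO(q)$,
so $\CF$ is compact. Its normal bundle $\pi^*\nu$ has a tautological
framing.

The pullback of a Bott connection on $\nu$ is a Bott connection for
$\CF$. With this choice $c_{2j}=\pi^*\mu_j$, where the form $\mu_j$
represents $p_j(M)$. In particular, $\mu_k$ is a form of top degree on
$M$ with nonzero integral.

On a fibre of $\pi$, the connection matrix in the tautological framing
is the Maurer--Cartan form of $\SO(q)$. Thus $h_{2j}$ restricts to the
invariant form representing the primitive class $\tau_j$ that
transgresses to the universal class $p_j$. These classes generate
\[
 H^*(\SO(4k-1);\R)=\Lambda(\tau_1,\ldots,\tau_{2k-1}).
\]

Let $1\leq j\leq2k-1$ with $j\neq k$. Then $\mu_j=d\zeta_j$ for some
form $\zeta_j$ on $M$. This holds by part (2) when $j<k$, and for
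dimensional reasons when $j>k$. Hence
\[
 \widetilde h_j=h_{2j}-\pi^*\zeta_j
\]
is a closed form on $P$ that restricts to $\tau_j$ on each fibre. For
$S\subset\{k+1,\ldots,2k-1\}$, put
\[
 \omega_S=h_{2k}\wedge\bigwedge_{j\in S}h_{2j}\wedge c_{2k},
 \qquad
 \vartheta_S=\bigwedge_{\substack{1\leq j\leq2k-1\\ j\notin S\cup\{k\}}}
 \widetilde h_j.
\]
The form $\vartheta_S$ is closed. The form $\omega_S$ is the image of
a cocycle of $W_q$, since $c_{2j}c_{2k}$ has degree at least $8k>2q$
whenever $j\geq k$.

Suppose that $\omega_S$ and $\omega_{S'}$ have the same degree.
Because $c_{2k}$ is pulled back from a top-degree form on $M$,
integration along the fibres gives
\[
 \int_P\omega_S\wedge\vartheta_{S'}
 =\pm\,p_k[M]\int_{\SO(q)}
 \tau_k\prod_{j\in S}\tau_j\prod_{j\notin S'\cup\{k\}}\tau_j.
\]
If $S=S'$, the last product contains every generator once, and the
integral is nonzero. If $S\neq S'$, equality of degrees implies
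$S\not\subset S'$. The product then contains a repeated generator and
vanishes. The classes $[\omega_S]$ are therefore linearly independent.
\end{proof}

\section{Examples}

\begin{example}[Dimension four]\label{ex:four}
The action on $\CP^2$ with homogeneous weights $0,1,2$ has three fixed
points, with signs $+,-,+$. Take four copies of $\CP^2$. In each copy,
join the negative hole to one positive hole. Join the four remaining
holes to a negatively oriented block from Lemma~\ref{lem:block}. This
gives a periodic flow on
\[
 M=4\,\CP^2\ \#\ (S^2\times S^2)\ \#\ 4\,(S^1\times S^3),
\]
where the coefficients denote repeated connected sums. Here
$\chi(M)=0$, $\sign(M)=4$, and $p_1[M]=12$. The normal frame bundle is
a closed seven-manifold $P$ with a compact framed foliation of
codimension three, and
\[
 \int_Ph_2c_2=\pm12\int_{\SO(3)}\tau_1\neq0.
\]
Every smooth foliation of $M$ by circles has leaves of unbounded
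length. Otherwise it would be Riemannian of codimension three, which
would force $p_1[M]=0$.
\end{example}

\begin{example}[Pontryagin classes above the codimension]
Let $M$ be as in Example~\ref{ex:four}. The product $M^m$ has a
foliation of codimension $3m$ whose leaves are $m$-tori. Its normal
bundle $\nu$ is stably isomorphic to $T(M^m)$, so
\[
 p_1(\nu)^m[M^m]=m!\,12^m.
\]
Thus the Pontryagin ring of a compact foliation of codimension $q=3m$
can be nonzero in degree $4q/3$. For Riemannian foliations it vanishes
above degree $q$.
\end{example}

\section{Rigid classes and unframed foliations}

Theorem~\ref{thm:main} shows that compactness of the leaves does not
force the secondary classes to vanish. It does not determine which of
them can be nonzero, and two cases remain undecided here.

First, the classes realized above satisfy $i_1+|J|=q+1$, so they are
not rigid. The computation in Section~\ref{sec:secondary} suggests
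looking for a compact foliation with two-dimensional leaves on a
manifold whose only nonzero Pontryagin class is the top one. Our
surgery produces only one-dimensional leaves.

Second, these classes involve generators $h_i$ with $i$ even, and so
they depend on the framing. Whether a nonresidual secondary class in
$H^*(WO_q)$ can be nonzero for a compact foliation of a closed
manifold is not answered by this construction.

\end{document}
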